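\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Fc}{\mathscr F}
\newcommand{\Oc}{\mathscr O}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\dbar}{\overline\partial}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Topological rigidity for foliations on the complex projective plane}
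\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Fc$ be a holomorphic foliation of degree at least $2$ on $\P^2$ with only hyperbolic singularities. If $\Fc$ has an invariant line, then every homeomorphism of $\P^2$ carrying $\Fc$ to a holomorphic foliation is homotopic, along the leaves, to a projective or anti-projective transformation. This proves Ilyashenko's total rigidity conjecture for generic polynomial vector fields in every degree. The conclusion also holds without an invariant line when the homeomorphism is a $C^1$ diffeomorphism, or when $\Fc$ has dense leaves and non-discrete holonomy. These statements follow from a rigidity theorem, valid in every dimension, for foliations by curves with ample canonical bundle. The main tool is a non-linear Kodaira vanishing theorem, proved with harmonic sections.
\end{abstract}

\maketitle
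\tableofcontents

\noindent{\bf MSC 2020:} Primary 37F75, 32M25; Secondary 34M45, 58E20.

\smallskip
\noindent{\bf Keywords:} Singular holomorphic foliation, polynomial vector field, topological rigidity, harmonic section, holonomy.

\section{Introduction}

Let $X$ be a compact connected complex manifold of dimension $k\geq 2$, and let $\Fc$ be a holomorphic foliation of $X$ by Riemann surfaces with finite singular set. The local generators of $\Fc$ define a line bundle $T_\Fc$ and a morphism $\iota:T_\Fc\to\Tan(X)$ which vanishes exactly on $\Sing(\Fc)$. The dual $K_\Fc$ of $T_\Fc$ is the {\it canonical bundle} of $\Fc$. For a foliation of degree $d$ on $\P^k$ it is $\Oc(d-1)$, so it is ample when $d\geq2$.

We say that a singular point is {\it of generic type} if, in suitable local coordinates, $\Fc$ is generated by
\begin{equation}\label{e:linear}
v=\sum_{j=1}^k\lambda_jx_j\frac{\partial}{\partial x_j}\quad\text{with $\lambda_1,\ldots,\lambda_k$ linearly independent over $\Q$.}
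\end{equation}
On a surface, a singular point is {\it hyperbolic} if its two eigenvalues are non-zero and have non-real ratio. Such a point is of generic type by Poincar\'e's linearization theorem. On $\P^k$, Siegel's theorem shows that almost every foliation of a given degree $d\geq 2$ has only singularities of generic type.

Dinh, Nguy\^en and Sibony \cite{DNS}, extending work of Forn{\ae}ss and Sibony \cite{FS}, described the positive $dd^c$-closed currents directed by a foliation with hyperbolic singularities on a compact K\"ahler surface. Their theorem explains how the leaves are distributed. The study of generic complex differential equations has a second classical theme, which is rigidity: does the partition into leaves, as a purely topological object, determine the equation? This is the question we consider.

A {\it conjugacy} between $(X,\Fc)$ and $(X',\Fc')$ is a homeomorphism $\varphi:X\to X'$ which maps $\Sing(\Fc)$ onto $\Sing(\Fc')$ and leaves onto leaves. A leaf meets a flow box in countably many plaques. Hence $\varphi$ sends small plaques into plaques and induces homeomorphisms $\widehat\varphi$ between small transversals. We call $\varphi$ {\it transversely holomorphic} (resp.\ {\it transversely $C^1$}) if all the maps $\widehat\varphi$ are holomorphic (resp.\ $C^1$ diffeomorphisms). Two continuous maps $X\to X'$ are {\it leafwise homotopic} if they are joined by a homotopy in which each point either moves inside a leaf of $\Fc'$ or stays at a singular point.

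Ilyashenko \cite{Il78} discovered that a generic polynomial foliation $\Fc$ of $\C^2$, extended to $\P^2$, is rigid in a local sense. If $\Fc'$ is close to $\Fc$ and conjugate to it by a homeomorphism close to the identity, then the two are affinely equivalent. Shcherbakov \cite{Sh}, Nakai \cite{Nakai}, G\'omez-Mont \cite{GM}, Lins Neto--Sad--Sc\'ardua \cite{LSS} and Loray--Rebelo \cite{LR} weakened the genericity assumptions and treated other manifolds. The resulting theorems on foliations concern deformations, or conjugacies close to the identity.

The {\it total rigidity conjecture} \cite{Il07} removes the closeness assumptions. It asserts that a generic polynomial foliation is conjugate to only finitely many others, up to affine equivalence. Ilyashenko and Moldavskis \cite{IM} proved it for quadratic vector fields by means of the Baum--Bott indices. Ram\'irez \cite{Ra} then showed that, in the quadratic case, there is a single class if the conjugacy preserves the orientation of the leaves. To our knowledge, the conjecture was open in every degree $d\geq3$.

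We say that the holonomy of $\Fc$ is {\it non-discrete} if there are transversal discs $D\Subset D'$ and holonomy maps $D\to D'$, different from the identity, which converge uniformly to the identity. Denote by $c$ the complex conjugation of $\P^2$. Our first theorem makes no assumption on $\Fc'$.

\begin{theorem}\label{T:main}
Let $\Fc$ be a foliation of degree $d\geq2$ on $\P^2$ with only hyperbolic singularities, and let $\varphi$ be a conjugacy between $\Fc$ and an arbitrary holomorphic foliation $\Fc'$ of $\P^2$. Assume one of the following conditions:
\begin{itemize}
\item[(a)] $\Fc$ has a smooth invariant algebraic curve, for instance an invariant line;
\item[(b)] every leaf of $\Fc$ is dense and the holonomy of $\Fc$ is non-discrete;
\item[(c)] $\varphi$ is transversely $C^1$.
\end{itemize}
Then there is $g\in{\rm PGL}(3,\C)$ such that $\varphi$ is leafwise homotopic to $g$ or to $c\circ g$, according as $\varphi$ preserves or reverses the orientation of the leaves. This map carries $\Fc$ to $\Fc'$.
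\end{theorem}

A polynomial vector field of degree $d\geq2$ on $\C^2$, chosen outside a proper real algebraic subset, defines a foliation of degree $d$ on $\P^2$ which has only hyperbolic singularities and leaves the line at infinity $L_\infty$ invariant, see \cite{IY}. So case (a) gives the conjecture, with an explicit genericity condition.

\begin{corollary}\label{C:total}
Let $\Fc$ be a foliation of degree $d\geq2$ on $\P^2$ with only hyperbolic singularities, for which $L_\infty$ is invariant. The foliations which are conjugate to $\Fc$ and leave $L_\infty$ invariant form finitely many classes under the affine group of $\C^2$. If $L_\infty$ is the only invariant line of $\Fc$, each of them is affinely equivalent to $\Fc$ or to its complex conjugate.
\end{corollary}

Condition (b) holds on the open sets of foliations constructed in every degree by Loray and Rebelo \cite{LR}. Case (c) says that the smooth classification of foliations with hyperbolic singularities is the projective one, up to complex conjugation. Its proof uses the theorem of \cite{DNS}. Some condition such as (a), (b) or (c) is needed, because the Jouanolou foliations are structurally stable, see Alvarez--Deroin \cite{AD} for degree $2$ and Gehlawat \cite{Ge} for every degree.

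The three conditions serve only to show that $\varphi$ or $c\circ\varphi$ is transversely holomorphic. The main difficulty is to recover the complex structure along the leaves, and this can be done in any dimension.

\begin{theorem}\label{T:general}
Let $\Fc$ and $\Fc'$ be foliations by Riemann surfaces on projective manifolds $X$ and $X'$ of dimension $k\geq2$. Assume that $K_\Fc$ and $K_{\Fc'}$ are ample and that all singularities are of generic type. Then every transversely holomorphic and orientation preserving conjugacy $\varphi$ between them is leafwise homotopic to a biholomorphism $X\to X'$ which carries $\Fc$ to $\Fc'$.
\end{theorem}

Ampleness cannot simply be dropped. Indeed, suspend a fixed representation of a surface group in ${\rm PGL}(2,\C)$ over two non-isomorphic curves of the same genus. The two foliations are conjugate by a transversely holomorphic diffeomorphism, but the two ruled surfaces are not isomorphic.

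In the earlier works, the complex structure of the leaves is controlled either by deformation theory, through the vanishing of $H^1(X,T_\Fc)$, or, in degree $2$, by finitely many numerical invariants. We proceed differently. Over each point $x\in X$ we place the universal covering of the leaf through $\varphi(x)$. Since $\varphi$ is transversely holomorphic, these coverings form a complex manifold $Z$. The fibers over the singular points can be filled in with copies of $\C$, and the problem becomes that of finding a holomorphic section of $Z\to X$. The positivity of $K_{\Fc'}$ gives a maximum principle for the equation of harmonic sections. The positivity of $K_\Fc$ prevents approximate solutions from escaping to infinity. A Bochner formula then shows that the harmonic section is holomorphic.

Several ingredients come from other contexts. The manifold $Z$ is a variant of the skew cylinders of Ilyashenko and of the covering tubes of Brunella, see \cite{Br}. The heat flow is that of Eells--Sampson \cite{ES} and Hartman \cite{Ha}, and harmonic sections of flat bundles were constructed by Diederich--Ohsawa \cite{DO}, Donaldson \cite{Do} and Corlette \cite{Co}. Our families are not flat, and the uniform estimate is proved here by a different argument. The Bochner formula is an adaptation of Siu's \cite{Siu}. Harmonic maps were used by Jost and Yau \cite{JY} for the rigidity of Kodaira fibrations, which are non-singular examples of foliations with ample canonical bundle.

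Section \ref{S:strategy} states three intermediate theorems and deduces the above results from them. They are proved in Sections \ref{S:harmonic}, \ref{S:family} and \ref{S:transverse}. Two facts on holonomy, needed for cases (a) and (b), are established in the appendices.

\smallskip
\noindent{\bf Main Notation.} We write $X^\circ:=X\setminus\Sing(\Fc)$ and $X'^\circ:=X'\setminus\Sing(\Fc')$. The flow of a vector field $v$ is $\exp(tv)$, while $\Exp$ is the geodesic exponential map of the leaves. The unit disc is $\D$, and $r\D$ is the disc of radius $r$ about $0$. The letter $C$ stands for a positive constant which may change from line to line.

\section{Hadamard families and strategy for the proofs of the main theorems}\label{S:strategy}

\subsection{Holomorphic sections of Hadamard families}

Let $\pi:Z\to X$ be a holomorphic submersion with one-dimensional fibers, and let $V:=\ker d\pi$ carry a smooth Hermitian metric. Take local holomorphic coordinates $(x,z)$ on $Z$ with $\pi(x,z)=x$, and write $|\partial/\partial z|^2=e^{\psi(x,z)}$. The form $\Theta:=i\partial\dbar\psi$ is globally defined and represents $2\pi c_1(V^*)$.

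\begin{definition}\label{D:family}
We call $\pi:Z\to X$ a {\it Hadamard family} if
\begin{enumerate}
\item $\Theta\geq0$ on $Z$;
\item each fiber is connected, simply connected and complete for the metric $e^\psi|dz|^2$;
\item $\pi$ has a continuous section.
\end{enumerate}
\end{definition}

By (1), the fibers have non-positive curvature. A continuous section of a submersion can be approximated by smooth sections, so there is a smooth section $s_0$. By the Cartan--Hadamard theorem, the exponential maps of the fibers give a diffeomorphism $s_0^*V\to Z$. Consequently:
\begin{itemize}
\item the points within a given fiber distance of $s_0$ form a compact set;
\item every smooth section is joined to $s_0$ by a smooth homotopy along geodesics of the fibers;
\item the class $e(Z):=\{s^*\Theta\}\in H^2(X,\R)$ is the same for all smooth sections $s$.
\end{itemize}

\begin{theorem}\label{T:section}
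Let $Z$ be a Hadamard family over a compact connected complex manifold $X$ of dimension $k\geq2$. If $e(Z)$ is a K\"ahler class, then $Z$ has a holomorphic section.
\end{theorem}

When $Z$ is an affine bundle modelled on a negative line bundle $L$, this is Kodaira's theorem $H^1(X,L)=0$. The next statement links Hadamard families with conjugacies.

\begin{theorem}\label{T:family}
Under the hypotheses of Theorem \ref{T:general}, there are a Hadamard family $Z$ over $X$ with $e(Z)=2\pi c_1(K_\Fc)$ and a holomorphic map $\Pi:Z\to X'$, such that $\Pi\circ s$ is leafwise homotopic to $\varphi$ for every continuous section $s$ of $Z$.
\end{theorem}

The dynamics of the foliation enters only in the third statement.

\begin{theorem}\label{T:transverse}
Under the hypotheses of Theorem \ref{T:main}, the foliation $\Fc'$ has degree $d$ and only hyperbolic singularities, and one of the maps $\varphi$ and $c\circ\varphi$ is transversely holomorphic.
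\end{theorem}

\subsection{Proofs of the main theorems}

\begin{proof}[End of the proof of Theorem \ref{T:general}]
Let $Z$ and $\Pi$ be given by Theorem \ref{T:family}. Since $K_\Fc$ is ample, Theorem \ref{T:section} provides a holomorphic section $s$. The holomorphic map $g:=\Pi\circ s$ is leafwise homotopic to $\varphi$, so it has degree $1$ and induces an isomorphism in homology. A curve has non-zero homology class in a projective manifold, so $g$ contracts no curve. A finite map of degree $1$ onto a manifold is a biholomorphism. Finally, for $x\in X^\circ$ the point $g(x)$ lies on the leaf through $\varphi(x)$. Hence $g$ maps leaves into leaves and carries $\Fc$ to $\Fc'$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T:main}]
Every homeomorphism of $\P^2$ preserves the orientation, since the intersection form is positive definite. By Theorem \ref{T:transverse}, we can apply Theorem \ref{T:general} either to $\varphi$ or to $c\circ\varphi$, which conjugates $\Fc$ to the holomorphic foliation $c_*\Fc'$. In the first case $\varphi$ preserves the transverse orientation, hence also that of the leaves. In the second case it reverses both.
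\end{proof}

\begin{proof}[Proof of Corollary \ref{C:total}]
By case (a) of Theorem \ref{T:main}, each foliation in question is $g_*\Fc$ or $c_*g_*\Fc$ for some $g\in{\rm PGL}(3,\C)$. The line $g^{-1}(L_\infty)$ is invariant by $\Fc$ and determines $g$ up to left composition with an affine map. By the Camacho--Sad formula, every invariant line contains a singular point. A hyperbolic singular point has only two separatrices, so there are finitely many invariant lines. If $L_\infty$ is the only one, then $g$ is affine.
\end{proof}

\section{Existence and properties of harmonic sections}\label{S:harmonic}

This section contains the proof of Theorem \ref{T:section}. Fix a K\"ahler form $\omega=i\sum g_{j\bar l}\,dx_j\wedge d\bar x_l$ in the class $e(Z)$, a smooth section $s_0$, and an auxiliary Riemannian metric on $Z$. Put $\Delta:=\sum g^{j\bar l}\partial_j\partial_{\bar l}$. Functions are integrated against $\omega^k$, and $\|\cdot\|$ is the $L^2$ norm.

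\subsection{The tension field and a differential inequality}

Let $s$ be a smooth section, given locally by $z=s(x)$. Define
$$a:=\dbar s\otimes\frac{\partial}{\partial z},\qquad \Sigma:=s^*\Theta .$$
Changes of coordinates on $Z$ are holomorphic, so $a$ is a global $(0,1)$-form with values in $s^*V$. It vanishes exactly when $s$ is holomorphic. Let $D$ be the pull-back of the Chern connection of $V$. It is a unitary connection, and in the frame $\partial/\partial z$ we have
\begin{equation}\label{e:connection}
D=d+s^*(\partial\psi)=d+\sum_j\psi_j\,dx_j+\psi_z\,ds,\qquad D^2=i\Sigma .
\end{equation}
The $(0,2)$-part of $Da$ is $\psi_z\,\dbar s\wedge\dbar s=0$. So $Da$ is a $(1,1)$-form. Its trace is the {\it tension field}
\begin{equation}\label{e:tension}
\tau=\tau(s):=\sum_{j,l}g^{j\bar l}\big(s_{j\bar l}+(\psi_j+\psi_zs_j)s_{\bar l}\big)\frac{\partial}{\partial z},
\end{equation}
where the subscripts of $s$ and $\psi$ denote partial derivatives. We call $s$ {\it harmonic} if $\tau(s)=0$.

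Pointwise computations are made in holomorphic coordinates for which $(g_{j\bar l})$ is the identity matrix at the given point. Let $H(u,u'):=\partial\dbar\psi(u,\overline{u'})$ be the semi-positive Hermitian form associated with $\Theta$, and put $H(u):=H(u,u)$. Consider the $(1,0)$-vectors
$$a_j:=s_{\bar j}\frac\partial{\partial z},\qquad b_j:=\frac\partial{\partial x_j}+s_j\frac\partial{\partial z}.$$
Then $s_*\partial_j=b_j+\overline{a_j}$ and $\tau=\sum D_ja_j$. The coefficient of $i\,dx_j\wedge d\bar x_j$ in $\Sigma$ is $H(b_j)-H(a_j)$, whence
\begin{equation}\label{e:trace}
k\,\Sigma\wedge\omega^{k-1}=\sum_j\big(H(b_j)-H(a_j)\big)\,\omega^k .
\end{equation}

Suppose now that $s$ depends smoothly on a real parameter $\sigma$. Let $\delta:=(\partial s/\partial\sigma)\,\partial/\partial z$ be its velocity, so that $s_*\partial_\sigma=\delta+\overline\delta$. Formula \eqref{e:connection} remains valid on the product of $X$ with the parameter interval, and it gives
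\begin{equation}\label{e:commutators}
D_\sigma a_j=D_{\bar j}\delta,\qquad [D_j,D_{\bar j}]=H(a_j)-H(b_j),\qquad [D_\sigma,D_j]=H(b_j,\delta)-H(\delta,a_j).
\end{equation}
We write $|D\delta|^2:=\sum_j(|D_j\delta|^2+|D_{\bar j}\delta|^2)$.

\begin{lemma}\label{L:inequality}
Every smooth one-parameter family of sections satisfies
$$2\Re\langle D_\sigma\tau,\delta\rangle\leq\Delta|\delta|^2-|D\delta|^2 .$$
\end{lemma}

\begin{proof}
From \eqref{e:commutators} we get
\begin{align*}
D_\sigma\tau&=\sum_jD_jD_{\bar j}\delta+\sum_j\big(H(b_j,\delta)-H(\delta,a_j)\big)a_j,\\
\Delta|\delta|^2&=2\Re\sum_j\langle D_jD_{\bar j}\delta,\delta\rangle+|D\delta|^2+\sum_j\big(H(b_j)-H(a_j)\big)|\delta|^2 .
\end{align*}
The vectors $a_j$ and $\delta$ lie in the same complex line. Therefore
$$H(\delta,a_j)\langle a_j,\delta\rangle=H(a_j)|\delta|^2=H(\delta)|a_j|^2 .$$
It follows that
$$\Delta|\delta|^2-|D\delta|^2-2\Re\langle D_\sigma\tau,\delta\rangle=\sum_j\Big[\big(H(b_j)+H(a_j)\big)|\delta|^2-2\Re\big(H(b_j,\delta)\langle a_j,\delta\rangle\big)\Big].$$
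Since $H\geq0$, the Cauchy--Schwarz inequality yields
$$|H(b_j,\delta)\langle a_j,\delta\rangle|\leq H(b_j)^{1/2}H(\delta)^{1/2}|a_j||\delta|=H(b_j)^{1/2}H(a_j)^{1/2}|\delta|^2 .$$
So each bracket is non-negative.
\end{proof}

\subsection{A priori estimates}

The following estimate is the main step. A section with bounded tension and very far from $s_0$ would point in a direction which nearly trivializes $s_0^*V$. This is impossible because that bundle has non-zero degree.

\begin{proposition}\label{P:C0}
For every $M>0$, the smooth sections $s$ with $|\tau(s)|\leq M$ are at uniformly bounded fiber distance from $s_0$.
\end{proposition}

\begin{proof}
Let $(s_\sigma)_{0\leq\sigma\leq1}$ be the geodesic homotopy from $s_0$ to $s$. Then $D_\sigma\delta=0$, and $\rho:=|\delta|$ is independent of $\sigma$ and equal to the fiber distance from $s_0$ to $s$. Put $R:=\max\rho$. We may assume $R\geq1$. The constants below depend on $M$ but not on $s$.

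We have $\partial_\sigma\langle\tau,\delta\rangle=\langle D_\sigma\tau,\delta\rangle$. Integrating Lemma \ref{L:inequality} in $\sigma$ gives
\begin{equation}\label{e:distance}
\int_0^1|D\delta|^2d\sigma\leq\Delta\rho^2+2\big(|\tau(s_0)|+|\tau(s)|\big)\rho\leq\Delta\rho^2+CR .
\end{equation}
In particular $\Delta\rho^2\geq-CR$. By the Green representation formula on $X$,
\begin{equation}\label{e:Green}
R^2\leq C\|\rho\|^2+CR .
\end{equation}
It is therefore enough to prove that $\|\rho\|^2\leq CR^{3/2}$.

\smallskip\noindent{\bf Step 1: estimates along the homotopy.}
Integrating \eqref{e:distance} over $X$, we obtain
\begin{equation}\label{e:L2}
\int_0^1\|D\delta\|^2d\sigma\leq CR .
\end{equation}
Where $\rho\neq0$, we have $2\rho\,\partial_j\rho=\langle D_j\delta,\delta\rangle+\langle\delta,D_{\bar j}\delta\rangle$. As $V$ has rank one, these two terms have moduli $\rho|D_j\delta|$ and $\rho|D_{\bar j}\delta|$. Hence
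\begin{equation}\label{e:Kato}
\big||D_j\delta|-|D_{\bar j}\delta|\big|\leq2|\partial_j\rho|\leq|D_j\delta|+|D_{\bar j}\delta| .
\end{equation}
This holds almost everywhere on $X$, because $D\delta$ and the differential of the Lipschitz function $\rho$ vanish almost everywhere on $\{\rho=0\}$. By \eqref{e:L2} and \eqref{e:Kato},
\begin{equation}\label{e:drho}
\|d\rho\|\leq CR^{1/2}.
\end{equation}
By \eqref{e:L2} again, there is $\sigma_*\in[0,1/R]$ at which $\|D\delta\|\leq CR$.

Let $0\leq\sigma\leq1/R$. The section $s_\sigma$ is within distance $1$ of $s_0$, so it takes its values in a fixed compact set. On this set, $H(u)\leq C|u|^2$ for $u\in V$. From $D_\sigma a_j=D_{\bar j}\delta$ and \eqref{e:L2} we get
$$\|a(s_\sigma)\|\leq\|a(s_0)\|+\int_0^{1/R}\|D\delta\|\,d\sigma\leq C .$$
The integral of the left hand side of \eqref{e:trace} depends only on $e(Z)$. We deduce that
\begin{equation}\label{e:energy}
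\int_X\sum_j\big(H(b_j)+H(a_j)\big)\leq C\qquad\text{for }0\leq\sigma\leq1/R .
\end{equation}

\smallskip\noindent{\bf Step 2: use of the degree.}
Define
$$I(\sigma):=\int_X\rho^2\,s_\sigma^*\Theta\wedge\omega^{k-1}.$$
The form $s_0^*\Theta-\omega$ is the differential of a fixed smooth $1$-form. Stokes' theorem and \eqref{e:drho} give
$$\big|I(0)-\|\rho\|^2\big|\leq CR\,\|d\rho\|\leq CR^{3/2}.$$
Next, Cartan's formula gives $\partial_\sigma(s_\sigma^*\Theta)=d\beta_\sigma$ with $\beta_\sigma:=\Theta(\delta+\overline\delta,ds_\sigma(\cdot))$. By the Cauchy--Schwarz inequality for $H$ and by \eqref{e:energy}, we have $\|\beta_\sigma\|\leq CR$ for $\sigma\leq1/R$. Thus $|I'(\sigma)|\leq CR\|d\rho\|\|\beta_\sigma\|\leq CR^{5/2}$ for these $\sigma$, and
$$|I(\sigma_*)-I(0)|\leq CR^{3/2}.$$
Finally, \eqref{e:trace}, \eqref{e:commutators} and an integration by parts show that
$$k\,I(\sigma)=-\int_X\sum_j\big\langle[D_j,D_{\bar j}]\delta,\delta\big\rangle=\int_X\sum_j\big(|D_{\bar j}\delta|^2-|D_j\delta|^2\big).$$
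At $\sigma=\sigma_*$, the first inequality in \eqref{e:Kato} gives $|I(\sigma_*)|\leq C\|D\delta\|\|d\rho\|\leq CR^{3/2}$. The three estimates together give $\|\rho\|^2\leq CR^{3/2}$, and \eqref{e:Green} now bounds $R$.
\end{proof}

For the derivatives we use Cheng's Liouville theorem \cite{Cheng}: a harmonic map with bounded image, from a Euclidean space to a complete simply connected manifold of non-positive curvature, is constant.

\begin{proposition}\label{P:C1}
For every $M>0$, the smooth sections $s$ with $|\tau(s)|\leq M$ have uniformly bounded differentials.
\end{proposition}

\begin{proof}
Suppose that $s_n$ are such sections and that $m_n:=\max|ds_n|=|ds_n(x_n)|$ tends to infinity. We may assume that $x_n$ converges to a point $x_\infty$. In a holomorphic chart in which $(g_{j\bar l}(x_\infty))$ is the identity, put $f_n(y):=s_n(x_n+y/m_n)$. These maps are defined on balls exhausting $\C^k$ and are uniformly Lipschitz. By Proposition \ref{P:C0}, their values lie in a fixed compact subset of $Z$. So a subsequence converges locally uniformly to a map $f:\C^k\to\pi^{-1}(x_\infty)$ with bounded image.

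Work near a point of $\C^k$, in a chart $(x,z)$ around its image by $f$. Equation \eqref{e:tension} shows that the $z$-component $z_n$ of $f_n$ satisfies
$$\sum g^{j\bar l}\big((z_n)_{j\bar l}+\psi_z\,(z_n)_j(z_n)_{\bar l}\big)=O(1/m_n).$$
By elliptic estimates, $z_n$ is locally bounded in $W^{2,q}$ for all finite $q$. Hence the convergence holds in $C^1$, and $df(0)\neq0$. The limit satisfies $\sum_j(f_{j\bar j}+\psi_zf_jf_{\bar j})=0$, which is the harmonic map equation for the metric of the fiber. This contradicts Cheng's theorem.
\end{proof}

\subsection{Construction of the holomorphic section}

\begin{proposition}\label{P:harmonic}
There is a smooth harmonic section.
\end{proposition}

\begin{proof}
Consider the equation $\partial s/\partial t=\tau(s)$ with initial value $s_0$. Under the diffeomorphism $Z\simeq s_0^*V$, this is a semilinear parabolic system for a section of a vector bundle, with the principal part of the heat equation. It has a smooth solution on a maximal time interval.

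Lemma \ref{L:inequality} with $\sigma=t$ and $\delta=\tau$ gives $\partial_t|\tau|^2\leq\Delta|\tau|^2$. By the maximum principle, $|\tau(s_t)|\leq\max|\tau(s_0)|$. Propositions \ref{P:C0} and \ref{P:C1} then bound $s_t$ in $C^1$, uniformly in $t$. Parabolic $L^q$ and Schauder estimates give uniform bounds on all derivatives, so the solution exists for all $t\geq0$.

The first identity in \eqref{e:commutators} and an integration by parts give
$$\frac d{dt}\int_X\sum_j|a_j|^2=2\Re\int_X\sum_j\langle D_{\bar j}\tau,a_j\rangle=-2\|\tau\|^2 .$$
So $\|\tau(s_{t_n})\|\to0$ along some sequence $t_n\to\infty$. A subsequence of $s_{t_n}$ converges smoothly to a harmonic section.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T:section}]
Let $s$ be harmonic. For forms $\alpha,\alpha'$ with values in $s^*V$, write $\langle\alpha,\alpha'\rangle:=e^\psi\alpha\wedge\overline{\alpha'}$ in the frame $\partial/\partial z$. The $(1,1)$-form $\gamma:=-i\langle a,a\rangle$ is semi-positive, and it vanishes only where $a$ does. By \eqref{e:connection},
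$$d\langle Da,a\rangle=\langle D^2a,a\rangle+\langle Da,Da\rangle=-\Sigma\wedge\gamma+\langle Da,Da\rangle .$$
Since $k\geq2$, Stokes' theorem gives
\begin{equation}\label{e:Siu}
\int_X\langle Da,Da\rangle\wedge\omega^{k-2}=\int_X\Sigma\wedge\gamma\wedge\omega^{k-2}.
\end{equation}

The $(1,1)$-form $Da$ is primitive because $\tau=0$. By the pointwise Hodge--Riemann relations, the left hand side of \eqref{e:Siu} is a negative constant times $\|Da\|^2$. For the right hand side, make a unitary change of coordinates at a given point so that $a_j=0$ for $j\geq2$. The integrand is then a positive constant times
$$|a_1|^2\sum_{j\geq2}\big(H(b_j)-H(a_j)\big)\,\omega^k=|a_1|^2\sum_{j\geq2}H(b_j)\,\omega^k\geq0 .$$
So both sides of \eqref{e:Siu} vanish. In particular $Da=0$, and $\gamma$ is closed. As $\Sigma$ is cohomologous to $\omega$, we conclude that
$$\int_X\gamma\wedge\omega^{k-1}=\int_X\gamma\wedge\Sigma\wedge\omega^{k-2}=0 .$$
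Hence $\gamma=0$ and $s$ is holomorphic.
\end{proof}

\section{Hadamard families in the foliation setting}\label{S:family}

We now prove Theorem \ref{T:family}. The maps $\widehat\varphi$ are holomorphic and injective, so they are biholomorphic onto their images. In particular, if $w$ is a holomorphic first integral of $\Fc'$ near a regular point, then $w\circ\varphi$ is a holomorphic first integral of $\Fc$. It is a submersion if $w$ is one.

\subsection{The conjugacy near the singularities}

Let $p\in\Sing(\Fc)$. Take coordinates as in \eqref{e:linear} on polydiscs $P$ and $P'$ centered at $p$ and $\varphi(p)$, with $\varphi(P)\subset P'$. Let $v,v'$ be the linear vector fields and $\lambda,\lambda'\in\C^k$ their vectors of eigenvalues.

\begin{lemma}\label{L:local}
After shrinking $P$, permuting the coordinates of $P'$ and multiplying $v'$ by a constant, we have $\lambda'=\lambda$ and
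$$\varphi(x)=\exp\big(t(x)v'\big)(Ax)\qquad\text{for }x\in P\setminus\{0\},$$
where $A$ is an invertible diagonal matrix and $t:P\setminus\{0\}\to\C$ is continuous.
\end{lemma}

\begin{proof}
Let $\varphi_1,\ldots,\varphi_k$ be the components of $\varphi$. The coordinate hyperplanes of $P'$ are invariant. Near a regular point, each of them is therefore the zero set of a submersive first integral. So $\{\varphi_j=0\}$ is a smooth invariant hypersurface of $P\setminus\{0\}$. By the Remmert--Stein theorem, it is analytic at $0$.

The ideal $I$ of its germ at $0$ is stable under $v$. Distinct monomials are eigenvectors of $v$ with distinct eigenvalues. Hence a monomial occurring in an element of $I$ belongs to $I+\mathfrak m^N$ for every $N$, where $\mathfrak m$ is the maximal ideal. It belongs to $I$ by Krull's intersection theorem. So the germ of $\{\varphi_j=0\}$ is a non-empty union of coordinate hyperplanes. Two different indices $j$ cannot share a hyperplane, because $\varphi$ preserves the topological dimension. After shrinking $P$ and permuting the coordinates, we thus have $\{\varphi_j=0\}=\{x_j=0\}$ for all $j$.

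Near a point of $\{x_j=0\}\setminus\{0\}$, the function $\varphi_j$ is the product of a continuous non-vanishing function and a holomorphic submersion vanishing on $\{x_j=0\}$. So $\varphi_j/x_j$ extends to a continuous non-vanishing function on $P\setminus\{0\}$. This set is simply connected, and we can write $\varphi_j=x_je^{u_j}$ with $u_j$ continuous there.

Let $\alpha\in\C^k$ satisfy $\sum\alpha_j\lambda'_j=0$. Outside the coordinate hyperplanes, the branches of $\sum\alpha_j\log y_j$ are first integrals of $v'$. Hence the branches of $\sum\alpha_j(\log x_j+u_j)$ are holomorphic first integrals of $v$. The function $U:=\sum\alpha_ju_j$ is therefore holomorphic outside the hyperplanes. It extends holomorphically to $P$ by the theorems of Riemann and Hartogs, and
$$v(U)=-\sum\alpha_j\lambda_j .$$
Evaluating at $0$ gives $\sum\alpha_j\lambda_j=0$. So $v(U)=0$, and $U$ is constant by \eqref{e:linear}.

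This holds for all $\alpha$ annihilating $\lambda'$. It follows that $\lambda'$ is proportional to $\lambda$, and we normalize $\lambda'=\lambda$. It also follows that $(u_1,\ldots,u_k)$ is a constant vector plus $t(x)\lambda$, with $t$ continuous.
\end{proof}

\begin{lemma}\label{L:modify}
The map $\varphi$ is leafwise homotopic to a continuous map $\phi:X\to X'$ such that
\begin{enumerate}
\item $\phi(x)=Ax$ near each singular point, with $A$ as in Lemma \ref{L:local};
\item $\phi(X^\circ)\subset X'^\circ$, and $w\circ\phi$ is holomorphic for each local holomorphic first integral $w$ of $\Fc'$ in $X'^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Shrink $P$ so that $A(P)\subset P'$. Let $0\leq\chi\leq1$ be a continuous function with compact support in $P$, equal to $1$ near $0$. For $0\leq\sigma\leq1$ and $x\in P\setminus\{0\}$, put
$$\phi_\sigma(x):=\exp\big((1-\sigma\chi(x))\,t(x)\,v'\big)(Ax).$$
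The modulus of each coordinate of $\phi_\sigma(x)$ lies between those of the corresponding coordinates of $Ax$ and $\varphi(x)$. So $\phi_\sigma(x)\in P'$, and $\phi_\sigma(x)\to0$ uniformly in $\sigma$ as $x\to0$. Doing this at each singular point, and leaving $\varphi$ unchanged elsewhere, we get a leafwise homotopy. Its end $\phi$ satisfies (1). For $x$ near a point $x_0\in P\setminus\{0\}$, we have $w(\phi(x))=w(\exp(t_0v')(Ax))$ with the constant $t_0:=(1-\chi(x_0))t(x_0)$. This gives (2).
\end{proof}

\subsection{Construction of the family}

Since $K_{\Fc'}$ is ample, $T_{\Fc'}$ has a smooth Hermitian metric for which $\log|v'|^2$ is plurisubharmonic for every local holomorphic frame $v'$. Through $\iota$, it induces a metric of non-positive curvature on each leaf. Consider, on the total space of $T_{\Fc'}$, the system
$$\dot y=\iota(u),\qquad \nabla_{\dot y}u=0,\qquad u(t)\in T_{\Fc',y(t)},$$
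where $\nabla$ is the Chern connection. It preserves $|u|$ and $X'$ is compact, so its flow is complete. Define a smooth map $\Exp:T_{\Fc'}\to X'$ by $\Exp(u(0)):=y(1)$. Solutions starting over a singular point are constant. The other solutions are the geodesics of the leaves. So the leaves are complete, and for $y\in X'^\circ$ the restriction of $\Exp$ to $T_{\Fc',y}$ is the universal covering of the leaf through $y$.

Let $Z$ be the total space of the topological line bundle $\phi^*T_{\Fc'}$, with projection $\pi$, and put $\Pi(x,\xi):=\Exp(\xi)$. We define two kinds of charts on $Z$.

\smallskip\noindent{\bf Charts outside the singular fibers.}
Let $(x_0,\xi_0)\in Z$ with $x_0\in X^\circ$. Take a flow box $(z,w)\in\D\times\D^{k-1}$ around $\Exp(\xi_0)$, whose plaques are the level sets of $w$. The map $(y,\xi)\mapsto(y,z(\Exp\xi))$ is a local diffeomorphism on $T_{\Fc'}$ near $\xi_0$. Hence $(x,z\circ\Pi)$ is a topological chart of $Z$ near $(x_0,\xi_0)$.

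Let $w_0$ be a transverse coordinate near $\phi(x_0)$, and let $h$ be the holonomy along the geodesic defined by $\xi_0$. Near $(x_0,\xi_0)$ we have $w\circ\Pi(x,\xi)=h(w_0(\phi(x)))$. By Lemma \ref{L:modify}, this is a holomorphic function of $x$. So $\Pi$ is holomorphic in the chart.

\smallskip\noindent{\bf Charts along a singular fiber.}
Let $p\in\Sing(\Fc)$, and view $v'$ as a frame of $T_{\Fc'}$ on $P'$. For $(x,\xi)$ in a neighbourhood of $\pi^{-1}(p)$, the solution with $u(0)=\xi$ stays over $P'$ for $0\leq t\leq1$. Write $u(t)=\zeta(t)v'$ and set $z(x,\xi):=\int_0^1\zeta(t)\,dt$. Then
$$\Pi(x,\xi)=\exp(zv')(Ax).$$
The function $z$ is smooth, and on $\pi^{-1}(p)$ it is the linear coordinate $\xi/v'$. Hence $(x,z)$ is a chart near each point of this fiber, and $\Pi$ is holomorphic in it.

\smallskip
The fiber coordinate of a chart of the first kind is a holomorphic function of $\Pi$, so it is holomorphic in every other chart. Since a holomorphic homeomorphism is biholomorphic, all the charts are compatible. Thus $Z$ is a complex manifold, $\pi$ is a holomorphic submersion and $\Pi$ is holomorphic.

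\begin{proof}[End of the proof of Theorem \ref{T:family}]
Over $X^\circ$, the map $\iota^{-1}\circ d\Pi$ is a holomorphic isomorphism $V\to\Pi^*T_{\Fc'}$. In a chart of the second kind it sends $\partial/\partial z$ to the frame $v'$, so it extends to an isomorphism on $Z$. Give $V$ the pulled back metric. Then $\Theta\geq0$. The fiber over $x\in X^\circ$ is isometric to the universal covering of a complete leaf, and the fiber over a singular point is a Euclidean plane. The zero section is continuous. So $Z$ is a Hadamard family.

If $s$ is a continuous section, then $(\sigma,x)\mapsto\Pi(\sigma s(x))$ is a leafwise homotopy from $\phi$ to $\Pi\circ s$. By Lemma \ref{L:modify}, $\Pi\circ s$ is leafwise homotopic to $\varphi$. In particular, $e(Z)=2\pi\varphi^*c_1(K_{\Fc'})$.

It remains to show that $\varphi^*c_1(T_{\Fc'})=c_1(T_\Fc)$. The map $\varphi$ preserves the total and the transverse orientations, hence the orientation of the leaves. Define $\Exp$ for $\Fc$ as we did for $\Fc'$. Near the zero section over $X^\circ$, the formula $\xi\mapsto\Exp^{-1}(\varphi(\Exp\xi))$ defines a continuous map $T_\Fc\to\varphi^*T_{\Fc'}$. On each fiber it is an orientation preserving embedding fixing the origin. It therefore preserves Thom classes, and the two bundles have the same Euler class on $X^\circ$. As $k\geq2$ and $\Sing(\Fc)$ is finite, the restriction $H^2(X,\R)\to H^2(X^\circ,\R)$ is injective. The two classes thus agree on $X$.
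\end{proof}

\section{Transverse regularity of conjugacies in the projective plane}\label{S:transverse}

Here we prove Theorem \ref{T:transverse}, so $X=X'=\P^2$. The leaves of \eqref{e:linear} are parametrized by $t\mapsto(x_1e^{\lambda_1t},x_2e^{\lambda_2t})$. When $\lambda_1/\lambda_2\notin\R$, we can keep the modulus of one coordinate fixed while the other tends to $0$. This gives the following property.

\smallskip
\noindent$(*)$ {\it In a linearizing bidisc of a hyperbolic singularity, the closure of each local leaf outside the axes contains both axes.}

\subsection{The singularities of the second foliation}

\begin{lemma}\label{L:hyperbolic}
The foliation $\Fc'$ has degree $d$ and only hyperbolic singularities.
\end{lemma}

\begin{proof}
The Milnor number of an isolated singularity is invariant under conjugacy \cite[Th.\,A]{CLS}. So $\Fc'$ has $d^2+d+1$ singular points, all non-degenerate, and its degree is $d$.

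Let $p'=\varphi(p)$ be one of them. It has a smooth separatrix $S'$, whose holonomy has multiplier $e^{2\pi i\eta}$, where $\eta$ is a ratio of the two eigenvalues, see \cite{IY}. In a small punctured bidisc at $p$, the set $\varphi^{-1}(S')$ is closed, is a union of local leaves, and is locally a single plaque. By $(*)$, it is a union of punctured axes. So some loop in $S'\setminus\{p'\}$ has holonomy topologically conjugate to a linear contraction. By the Schwarz lemma, its multiplier has modulus less than $1$. This multiplier is a power of $e^{2\pi i\eta}$, hence $\eta\notin\R$.
\end{proof}

\subsection{Foliations with an invariant curve}

We use the theorem of Shcherbakov and Nakai \cite{Sh,Nakai}: a germ of homeomorphism of $(\C,0)$ which conjugates two finitely generated non-solvable groups of holomorphic germs is holomorphic or anti-holomorphic.

\begin{proof}[Proof of Theorem \ref{T:transverse} in case {\rm(a)}]
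Let $\Gamma$ be the invariant curve. The holonomy group of the leaf $\Gamma\cap X^\circ$ is finitely generated, and it is non-solvable by Proposition \ref{P:nonsolvable}. The germ $\widehat\varphi$ conjugates it to the holonomy group of the image leaf. After replacing $\varphi$ with $c\circ\varphi$ if necessary, this germ is holomorphic.

Let $K\subset X^\circ$ be the set of points near which $\varphi$ is not transversely holomorphic. It is closed in $X^\circ$. It is a union of leaves, since holonomy maps are holomorphic, and so it does not meet $\Gamma$. By Riemann's removable singularity theorem, no plaque is isolated in $K$.

If $\overline K$ contains a singular point, then $K$ contains nearby points outside the two separatrices, so $\overline K$ contains both separatrices by $(*)$. It follows that $\overline K\cap\Gamma=\varnothing$, and that each point of $\overline K$ lies on a holomorphic disc contained in $\overline K$. The affine surface $\P^2\setminus\Gamma$ carries a smooth strictly plurisubharmonic function. By the maximum principle, this function cannot attain a maximum on $\overline K$. As $\overline K$ is compact, it is empty.
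\end{proof}

\subsection{Differentiable conjugacies and non-discrete holonomy}

Let $N:=\Tan(\P^2)/T_\Fc$ be the normal bundle of $\Fc$ over $X^\circ$. It is the restriction of $\Oc(d+2)$.

\begin{lemma}\label{L:linefield}
There is no continuous field of real lines in $N$.
\end{lemma}

\begin{proof}
The square of a unit vector in such a line would define a nowhere vanishing section of $N^{\otimes2}$. But $c_1(N)\neq0$ in $H^2(X^\circ,\R)$.
\end{proof}

\begin{lemma}\label{L:constant}
A continuous real function on $X^\circ$ which is constant on each leaf is constant.
\end{lemma}

\begin{proof}
By $(*)$, such a function is constant near each singular point. If it is not constant, it has infinitely many non-empty level sets which are compact and avoid the singular points. Each of them carries a non-zero positive $dd^c$-closed current directed by $\Fc$, see \cite{Garnett,BS}.

We apply \cite[Th.\,1.2]{DNS}. Its second alternative produces a non-zero class of square zero, which does not exist on $\P^2$. In the two other alternatives, there is at most one directed positive $dd^c$-closed current of mass $1$ which gives no mass to invariant algebraic curves. Hence all but at most one of our level sets contain an algebraic curve. This is impossible, since any two curves in $\P^2$ meet.
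\end{proof}

\begin{proof}[Proof of Theorem \ref{T:transverse} in case {\rm(c)}]
Since $X^\circ$ is connected, we may assume, replacing $\varphi$ with $c\circ\varphi$ if necessary, that the maps $\widehat\varphi$ preserve the orientation. The ratio $|\dbar\widehat\varphi|/|\partial\widehat\varphi|$ does not depend on the holomorphic coordinates of the two transversals. It thus defines a continuous function on $X^\circ$ which is constant on the leaves, hence constant by Lemma \ref{L:constant}. If the constant were not zero, the directions of maximal stretching of $d\widehat\varphi$ would contradict Lemma \ref{L:linefield}. So $\dbar\widehat\varphi=0$.
\end{proof}

Let $\xi$ be a non-vanishing holomorphic vector field defined near a point of a transversal. We call it a {\it limit field} if, on a fixed neighbourhood of that point, $\exp(t\xi)$ is a uniform limit of holonomy maps for each small real $t$. The use of such fields for rigidity goes back to \cite{Nakai,LR}.

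\begin{proof}[Proof of Theorem \ref{T:transverse} in case {\rm(b)}]
By Proposition \ref{P:flow}, there is a limit field. Holonomy maps carry limit fields to limit fields, and the leaves are dense, so there is one at every point of every transversal. If the values of the limit fields at each point were collinear over $\R$, they would define a continuous field of real lines in $N$. By Lemma \ref{L:linefield}, there are therefore two limit fields $\xi_1,\xi_2$ which are $\R$-independent at some point $q$.

The maps $f_t:=\widehat\varphi\circ\exp(t\xi_j)\circ\widehat\varphi^{-1}$ are uniform limits of holonomy maps of $\Fc'$, so they are holomorphic. They form a continuous local one-parameter group. For small $\epsilon>0$, the map $F:=\int_0^\epsilon f_\sigma\,d\sigma$ is a local coordinate, and $F\circ f_t=\int_t^{t+\epsilon}f_\sigma\,d\sigma$ is $C^1$ in $t$. So $f_t=\exp(t\xi_j')$ for a holomorphic vector field $\xi'_j$. For small real $t_1,t_2$ we then have
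$$\widehat\varphi\big(\exp(t_1\xi_1)\exp(t_2\xi_2)q\big)=\exp(t_1\xi_1')\exp(t_2\xi_2')\,\widehat\varphi(q).$$
Hence $\widehat\varphi$ is real analytic near $q$. Being open, it has non-zero Jacobian at some point. The set of points near which $\varphi$ is transversely $C^1$ is thus non-empty. It is an open union of leaves and every leaf is dense, so it is all of $X^\circ$. We are now in case (c).
\end{proof}

Together with Lemma \ref{L:hyperbolic}, the three cases prove Theorem \ref{T:transverse}.

\appendix

\section{Holonomy of an invariant curve}

The passage from solvable holonomy to a transversely affine structure is classical, see Sc\'ardua \cite{Sc}. We include the argument to show that no further genericity assumption is needed.

\begin{proposition}\label{P:nonsolvable}
Let $\Fc$ be a foliation of degree $d\geq2$ on $\P^2$ with only hyperbolic singularities, and let $\Gamma$ be a smooth invariant algebraic curve. Then the holonomy group $G$ of $\Gamma\cap X^\circ$ is not solvable.
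\end{proposition}

\begin{proof}
Assume that $G$ is solvable. By the Camacho--Sad formula, $\Gamma$ contains a singular point. So $G$ contains a germ $f(w)=\mu w$ with $0<|\mu|<1$, in a suitable coordinate.

\smallskip\noindent{\bf Step 1.} {\it There is a non-zero germ of meromorphic $1$-form $\theta$ which each element of $G$ multiplies by a constant.}

If $G$ is abelian, it is linear in $w$, and we take $\theta=dw/w$. Otherwise, the elements of $G$ tangent to the identity form a non-trivial normal subgroup, which is abelian because $G$ is solvable, see \cite[\S6]{IY}. Write one of its non-trivial elements as $\exp(\xi)$, with $\xi$ a formal vector field. For $h\in G$, the field $h_*\xi$ commutes with $\xi$, so it is a constant multiple of $\xi$. Taking $h=f$ shows that $\xi$ is a monomial. In particular it converges, and we take for $\theta$ its dual form.

\smallskip\noindent{\bf Step 2.} {\it All the singular points lie on an invariant algebraic curve.}

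Let $\Omega$ be a rational $1$-form defining $\Fc$. Transporting $\theta$ by holonomy gives, near each point of $\Gamma\cap X^\circ$, a closed meromorphic form which defines $\Fc$ and is determined up to a constant factor. So $\eta:=d\log(\theta/\Omega)$ is a single-valued closed meromorphic form near $\Gamma\cap X^\circ$, and $d\Omega=-\eta\wedge\Omega$.

Near a singular point on $\Gamma$, use coordinates as in \eqref{e:linear} with $\Gamma=\{x_2=0\}$. The multivalued first integral $w=x_2x_1^{-\lambda_2/\lambda_1}$ linearizes the local holonomy, which multiplies $\theta$ by a constant. Hence $\theta$ is a constant times $w^j\,dw/w$ for some integer $j$. As $dw/w$ is single-valued and meromorphic on the bidisc, so is $\eta$. Thus $\eta$ is meromorphic on a connected neighbourhood of $\Gamma$. Meromorphic functions on such a neighbourhood are rational \cite{Barth}, so $\eta$ is a closed rational form.

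Write locally $\Omega=u\,\Omega_0$, where $\Omega_0$ is holomorphic with isolated zeros, and set $\eta_0:=\eta+du/u$. Then $\eta_0$ is closed and $d\Omega_0=-\eta_0\wedge\Omega_0$. The poles of the forms $\eta_0$ do not depend on the choice of $\Omega_0$ and form an algebraic curve $Y$. In a flow box we can take $\Omega_0=dw$, and then $\eta_0$ is a function of $w$ times $dw$. So $Y$ is invariant. At a hyperbolic singular point, $\Omega_0$ vanishes but $d\Omega_0$ does not, since $\lambda_1+\lambda_2\neq0$. Hence every singular point lies on $Y$.

\smallskip\noindent{\bf Step 3.} {\it Counting the singular points.}

The singularities of $Y$ are nodes, because a hyperbolic point has exactly two separatrices, which are smooth and transverse. Let $m$ be the degree of $Y$, let $n$ be its number of nodes, and let $r$ be the number of singular points of $\Fc$ on its smooth part. On the normalization $\widetilde Y$, the foliation induces a section of $\Tan(\widetilde Y)\otimes K_\Fc$ with exactly $r+2n$ zeros, all simple. By the genus formula,
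$$r+2n=(3m-m^2+2n)+(d-1)m .$$
Since $n\leq m(m-1)/2$, Step 2 gives
$$d^2+d+1=r+n\leq\frac{m(2d+3-m)}2\leq\frac{(d+1)(d+2)}2 .$$
This is false for $d\geq2$.
\end{proof}

\section{Limit fields of non-discrete holonomy}

The following is a version of the renormalization arguments in \cite{Nakai,LR}.

\begin{proposition}\label{P:flow}
A foliation satisfying condition {\rm(b)} of Theorem \ref{T:main} has a limit field.
\end{proposition}

\begin{proof}
Let $g_n\neq\id$ be holonomy maps converging uniformly to the identity on a transversal disc $D$. The leaf $L$ containing a separatrix is dense, and it has a loop with contracting holonomy. So we can choose a coordinate $w\in5\D$ on a small disc in $D$, centered at a point of $L$, in which $f(w)=\mu w$ is a holonomy map, with $0<|\mu|<1$.

The leaf $L$ also meets $\D\setminus\{0\}$, so there is a holonomy germ $h$ with $h(0)\in\D\setminus\{0\}$. For $l$ large, $f_0:=f^l$ and $f_1:=h\circ f^l$ map $2\D$ injectively onto disjoint subsets of $\D$, with $|f_0'|,|f_1'|\geq\kappa$ for some $0<\kappa<1$. The $2^m$ compositions $f_I$ of length $m$ then have pairwise disjoint images and satisfy $|f_I'|\geq\kappa^m$.

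We first get rid of the fixed points of $g_n$. Put $\epsilon_n:=\sup_{2\D}|g_n-\id|>0$. For large $n$ we have $|g_n-\id|\leq1$ on $4\D$. By Jensen's formula, $g_n-\id$ has at most $C\log(1/\epsilon_n)$ zeros in $2\D$. Let $m$ be the least integer such that $2^m$ exceeds this bound, and choose $I$ of length $m$ such that $g_n$ has no fixed point in $f_I(2\D)$. Since $\kappa^{-m}$ is at most a power of $\log(1/\epsilon_n)$, we have $\kappa^{-m}\epsilon_n\to0$. By Koebe's one-quarter theorem, the holonomy map $f_I^{-1}\circ g_n\circ f_I$ is defined on $\D$ for large $n$. It has the form $\id+u_n$, where $u_n$ has no zero and $|u_n|\leq8\kappa^{-m}\epsilon_n$.

Put $M_n:=-\log|u_n(0)|$, which tends to infinity. The function $\log u_n$ has negative real part, so the Borel--Carath\'eodory inequality gives
$$\Big|\log\frac{u_n(w)}{u_n(0)}\Big|\leq4M_n|w|\qquad\text{for }|w|\leq1/2 .$$
Choose $j$ with $|\mu|M_n^{-2}<|\mu|^j\leq M_n^{-2}$. Uniformly on $\D$, the holonomy map $\widetilde g_n:=f^{-j}\circ(\id+u_n)\circ f^j$ satisfies
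$$\widetilde g_n(w)=w+e_n\big(1+O(1/M_n)\big),\qquad 0<|e_n|\leq|\mu|^{-1}M_n^2e^{-M_n},$$
where $e_n:=\mu^{-j}u_n(0)$. Along a subsequence, $e_n/|e_n|$ converges to some $e$ of modulus $1$. For $0\leq t\leq1/8$, the iterate of $\widetilde g_n$ of order $\lfloor t/|e_n|\rfloor$ converges uniformly on $\frac12\D$ to $w\mapsto w+te$. The inverse maps give the negative values of $t$ on $\frac14\D$. Hence $e\,\partial/\partial w$ is a limit field.
\end{proof}

\end{document}
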